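# Nilpotent Hamiltonians and automorphisms of spherical Cherednik algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dixmier proved in 1968 that the automorphism group of the first Weyl algebra is generated by two families of triangular automorphisms. We prove the corresponding theorem for spherical rational Cherednik algebras of arbitrarily large rank, in both the quantum and the Poisson case and for all parameters. It covers all irreducible Coxeter groups except those of types $A_n$ $(n\ge4)$ and $E_6$, the groups $G(m,p,n)$ with $p<m$, and all irreducible complex reflection groups of rank two.

More precisely, we classify the ad-nilpotent elements and show that every automorphism is a product of triangular automorphisms and one that preserves the standard filtration. In the Coxeter case the automorphism group is an amalgamated product, as in the theorem of Jung and van der Kulk.

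## 1. Introduction

In 1942 Jung [Jun42] showed that every polynomial automorphism of the plane is a product of affine and triangular ones. Together with the work of van der Kulk [vdK53], this presents the group as an amalgamated product. In 1968 Dixmier [Dix68] found that the automorphism group of the first Weyl algebra is generated by the maps
$$
(x,y)\mapsto (x,\;y+k'(x)),\qquad (x,y)\mapsto (x+k'(y),\;y),
$$
where $k$ is a polynomial. He also classified the ad-nilpotent elements, and in the same year Rentschler [Ren68] classified the locally nilpotent derivations of the plane. Makar-Limanov [ML84] later identified Dixmier's group with the group of area-preserving automorphisms of the plane.

These results were extended to the deformations and quantisations of $\mathbb C^2/\mathbb Z_m$ by Dixmier [Dix73], Makar-Limanov [ML90], Bavula and Jordan [BJ01] and Castellan [Cas23]. All these algebras have Gelfand–Kirillov dimension two. No such description is known for the higher Weyl algebras, whose automorphisms are the subject of a conjecture of Belov-Kanel and Kontsevich [BKK05].

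The higher-dimensional relatives of the algebras attached to $\mathbb C^2/\mathbb Z_m$ are the spherical rational Cherednik algebras $U=eH_{t,c}e$ of Etingof and Ginzburg [EG02]. They deform $\mathbb C[V\oplus V^*]^W$, where $W\subset GL(V)$ is a reflection group of rank $n$. For $t\ne0$ they are algebras of differential operators, and for $t=0$ they are the Poisson algebras of functions on Calogero–Moser spaces. They have the triangular automorphisms
$$
T_k:(x,y)\mapsto (x,\;y+\nabla k(x)),\qquad T'_k:(x,y)\mapsto (x+\nabla k(y),\;y), \tag{1}
$$
where $k$ is a $W$-invariant polynomial. In type $A$ these act transitively on the Calogero–Moser space, by a theorem of Berest and Wilson [BW00]. The automorphisms preserving the standard filtration are also understood, see Losev [Los22]. The question is whether anything else is needed to generate $\operatorname{Aut}U$. As far as we know, this has not been decided for any irreducible group of rank $n\ge2$.

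We show that nothing else is needed for a class of groups which we call *admissible*. It is defined in Section 3 and contains all the groups listed in the abstract. Let $\mathbf G$ be the group generated by the maps (1), and let $\mathbf F$ be the group of filtered automorphisms. For every admissible $W$ and all $t,c$ we prove that each ad-nilpotent element of $U$ is $\mathbf G$-conjugate to an element of $\mathbb C[x]^W$ or $\mathbb C[y]^W$, and that
$$
\operatorname{Aut}U=\mathbf G\,\mathbf F .
$$
For example, in types $B_n$ $(n\ge3)$, $H_3$, $H_4$, $E_7$ and $E_8$ we obtain
$$
\operatorname{Aut}U\cong PSL_2(\mathbb C)*_B\big(\mathbb C[V]^W_{\ge3}\rtimes B\big),
$$
where $B$ is a Borel subgroup and $\mathbb C[V]^W_{\ge3}$ is the additive group of invariants without terms of degree less than three.

As in Dixmier's paper, we shrink the Newton polygon of an ad-nilpotent element by triangular automorphisms. In rank one the leading form along an edge is analysed by factorising it, which is not possible in higher rank. Instead we study the Lagrangian cone along which the flow of the leading form goes to infinity.

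In Section 3 we use large abelian subgroups of $W$ to prove two non-degeneracy statements. In Section 4 we bound from above the multiplicity of a polynomial along a non-degenerate Lagrangian cone. In Section 5 we show that a nilpotent Hamiltonian would violate this bound unless its cone is the graph of $\nabla k$ for a polynomial $k$. This is the $k$ needed in (1). The theorems on Cherednik algebras follow in Sections 6 and 7.

## 2. Spherical Cherednik algebras and triangular automorphisms

Let $W\subset GL(V)$ be an irreducible complex reflection group of rank $n\ge 2$. Let $x_i$ and $y_i$ be dual coordinates on $V$ and $V^*$, and put
$$
X=V\oplus V^*,\qquad R=\mathbb C[X],\qquad \{y_i,x_j\}=\delta_{ij},\qquad \mathcal X=\mathbb C[x]^W,\qquad \mathcal Y=\mathbb C[y]^W .
$$
We write $d_1$ for the least degree of a non-constant element of $\mathcal X$, or equivalently of $\mathcal Y$. Then $d_1\ge2$, with equality exactly when $V\cong V^*$, that is, when $W$ is a Coxeter group.

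The algebra $H_{t,c}$ is generated by $W$, $\mathbb C[x]$ and $\mathbb C[y]$, with the usual action of $W$ and the relations
$$
[y,x]=t\langle y,x\rangle-\sum_s c_s\langle y,\alpha_s\rangle\langle\alpha_s^\vee,x\rangle\,s
$$
for linear $x$ and $y$. The sum is over the reflections, and $c$ is conjugation invariant. Let $U=eH_{t,c}e$, where $e=|W|^{-1}\sum_{w\in W} w$. For $t\ne0$ put $\operatorname{ad}_FG=t^{-1}[F,G]$. For $t=0$ the algebra $U$ is commutative, and $\operatorname{ad}_FG$ is the Poisson bracket obtained as the limit of this expression. By $\operatorname{Aut}U$ we mean the group of automorphisms preserving both product and bracket.

We use the following standard facts [EG02, EM10]. Normal ordering identifies $U$ with $R^W$ as a vector space, and makes $\mathcal X$ and $\mathcal Y$ subalgebras with zero bracket. For bihomogeneous $F,G\in R^W$, their product in $U$ is $FG$ plus terms whose bidegree is lower by $(j,j)$ with $j\ge1$. Their bracket is
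$$
\operatorname{ad}_FG=\{F,G\}+\big(\text{terms of bidegree lower than that of }FG\text{ by }(j,j),\ j\ge2\big). \tag{2}
$$
For $h=\sum x_iy_i$, the operator $\operatorname{ad}_h$ multiplies an element of bidegree $(i,j)$ by $i-j$. Finally, the Fourier isomorphism exchanges $V$ and $V^*$, so each statement below has a mirror version with $x$ and $y$ interchanged.

A *weight* is a non-zero pair $\mathsf w=(a,b)$ with $a,b\ge0$, assigned to $x$ and $y$ respectively. We write $\mathsf w(F)$ for the weighted degree of $F$ and $F_{\mathsf w}$ for its leading form.

We call $F\in U$ *nilpotent* if $\operatorname{ad}_F$ is locally nilpotent on $U$. We call $F\in R^W$ a *nilpotent Hamiltonian* if $\{F,\cdot\}$ is locally nilpotent on $R$.

**Lemma 2.1.** *If $F\in U$ is nilpotent, then $F_{\mathsf w}$ is a nilpotent Hamiltonian for every weight $\mathsf w$.*

*Proof.* Let $G\in R^W$ be $\mathsf w$-homogeneous. By (2), the component of $\operatorname{ad}_F^NG$ of weight $\mathsf w(G)+N(\mathsf w(F)-a-b)$ is $\{F_{\mathsf w},\cdot\}^NG$. Hence $\{F_{\mathsf w},\cdot\}$ is locally nilpotent on $R^W$. By a theorem of Vasconcelos [Vas69], a derivation of a domain of characteristic zero is locally nilpotent if it restricts to a locally nilpotent derivation of a subring over which the domain is integral. This applies to $R^W\subset R$. ∎

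For $k\in\mathcal X$ the derivation $\operatorname{ad}_k$ lowers $\deg_y$, so $k$ is nilpotent. We use the automorphisms (1) in the exponential form
$$
T_k=e^{-\operatorname{ad}_k}\quad(k\in\mathcal X),\qquad T_k'=e^{\operatorname{ad}_k}\quad(k\in\mathcal Y),
$$
see [EG02, §5] and [FHV21, §6]. Suppose that $k\in\mathcal X$ has degree $r+1\ge2$ and top homogeneous part $\bar k$. Then (2) gives
$$
(T_kF)_{\mathsf w}=F_{\mathsf w}\big(x,\;y+\nabla\bar k(x)\big),\qquad \mathsf w=(1,r). \tag{3}
$$
We denote by $\mathbf G$ the group generated by all $T_k$ and $T_k'$, and by $\mathbf F$ the group of automorphisms preserving the total degree.

## 3. Admissible groups and equivariant maps

We call $W$ *admissible* if it is a Coxeter group of type $H_3$ or $D_n$ $(n\ge3)$, or if it satisfies the following condition.

> **(A)** There is a non-zero $u\in V$ whose stabiliser $W_u$ acts irreducibly on $V/\mathbb Cu$ and contains an elementary abelian subgroup of rank $n-1$.

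In rank two, (A) holds for any non-zero $u$ on a mirror. For $G(m,p,n)$ with $p<m$, which includes $B_n$, take $W_u=G(m,p,n-1)\supset\mu_{m/p}^{\,n-1}$. For $F_4,H_4,E_7,E_8$ take $W_u$ of type $B_3,H_3,D_6,E_7$ respectively. Each of these stabilisers has $n-1$ pairwise orthogonal roots. Since $A_2=I_2(3)$ and $A_3=D_3$, all the groups listed in the abstract are admissible.

From now on $W$ is admissible. It is then also admissible as a subgroup of $GL(V^*)$.

A *frame* consists of a basis $e_1,\dots,e_n$ of $V$ and an elementary abelian $p$-subgroup $A\subset W$ acting on this basis by characters $\chi_1,\dots,\chi_n$. We require that for every $r\in\mathbb Z$ the characters $\chi_j\chi_1^r$, $2\le j\le n$, be independent over $\mathbb F_p$. We fix a frame as follows.

- Under (A), take $e_1=u$ and choose the other $e_j$ in a $W_u$-stable complement. The given subgroup acts faithfully on this complement, so $\chi_2,\dots,\chi_n$ are independent.
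- For $H_3$, and for $D_n$ with $n$ even, take $n$ orthogonal roots. Let $A$ be generated by the reflections in $e_2,\dots,e_n$.
- For $D_n$ with $n$ odd, take the standard basis and the group of even sign changes. The only relation is $\chi_1\cdots\chi_n=1$. It is not a product of characters $\chi_j\chi_1^r$, because $n-1$ is even.

The next lemma is familiar from the theory of essential and covariant dimension [BR97, KS07].

**Lemma 3.1.** *Let an elementary abelian $p$-group act linearly on a space $E$. Non-zero eigenfunctions in $\mathbb C(E)$ whose characters are independent over $\mathbb F_p$ are algebraically independent.*

*Proof.* Diagonalise the action and fix a monomial order. An eigenfunction has the same character as its leading Laurent monomial. A primitive integer relation between the leading exponents would therefore give a non-trivial relation between the characters. So the exponents are independent over $\mathbb Z$, and distinct monomials in the given functions have distinct leading terms. ∎

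**Proposition 3.2.** *Let $E$ be a representation of $W\times\mathbb C^*$. A non-zero $W$-equivariant rational map $\phi$ from $E$ to $V$ or $V^*$, homogeneous of non-zero weight, is dominant.*

*Proof.* By irreducibility, all components $\phi_j$ with respect to the frame are non-zero. The ratios $\phi_j/\phi_1$, $j\ge2$, are algebraically independent by Lemma 3.1. They have weight zero and $\phi_1$ does not, so $\phi_1$ is transcendental over them. ∎

The second statement concerns algebraic functions on $V$. Let $L$ be a finite extension of $\mathbb C(x)$ with a compatible action of $W$. Assume that $L$ embeds equivariantly in $\mathbb C(E)$ for some representation $E$ of $W$. The derivatives $\partial_u$, $u\in V$, extend uniquely to $L$.

**Proposition 3.3.** *Let $S\in L^W$ be homogeneous of degree $r+1$, where $r\ge1$ is an integer. If $S$ is not a polynomial, then the Hessian of $\partial_u^rS$ has rank $n-1$ for some $u\in V$.*

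*Proof.* The function $\partial_u^rS$ has degree one, so $x$ lies in the kernel of its Hessian. By the Jacobian criterion, it suffices to find $n-1$ algebraically independent first derivatives of $\partial_u^rS$.

Let $I\subset\operatorname{Sym}V$ be the ideal of constant coefficient operators that kill $S$, and let $C\subset V^*$ be its zero set. Both are homogeneous and $W$-stable. Since $S$ is not a polynomial, $C$ contains a non-zero point, and so $C$ spans $V^*$. Hence $I$ contains no power of a non-zero vector.

Put $\phi_j=\partial_{e_j}\partial_{e_1}^rS$ for $j\ge2$. These functions have characters $\chi_j\chi_1^r$, so by Lemma 3.1 we are done if none of them vanishes. They cannot all vanish, since then $\partial_{e_1}^rS$ would be a multiple of the first coordinate and $e_1^{r+2}$ would lie in $I$.

Under (A), the vectors $v$ in the complement with $\partial_v\partial_u^rS=0$ form a proper $W_u$-submodule, so no $\phi_j$ vanishes. For $D_n$ with $n$ odd, the $\phi_j$ are permuted transitively by $S_{n-1}$, and again none vanishes.

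For $H_3$, the group contains the cyclic permutation of $e_1,e_2,e_3$. If $\phi_2$ or $\phi_3$ vanished, then $\xi_1\xi_2=\xi_2\xi_3=\xi_3\xi_1=0$ on $C$. This would place $C$ in a union of three root lines, whereas $W$ permutes the fifteen root lines transitively.

It remains to treat $D_n$ with $n$ even. We use the standard basis $\epsilon_i$ and the frame $e_1=\epsilon_1+\epsilon_2$, $\epsilon_1-\epsilon_2$, $\epsilon_3\pm\epsilon_4,\dots$. Suppose that some $\phi_j$ vanishes. For $n=4$ we may assume by triality that $e_j=\epsilon_1-\epsilon_2$. Applying $W$ to $e_1^re_j\in I$ leaves two possibilities:

1. $\xi_i^2=\xi_l^2$ on $C$ for all $i,l$;
2. $n\ge6$ and $(\xi_i\pm\xi_k)(\xi_l\pm\xi_m)=0$ on $C$ for all distinct indices and all signs, so that $\xi_i\xi_l=0$ for $i\neq l$.

Thus $C$ is a finite union of lines $\mathbb C\ell$. In the first case each $\ell$ has the form $\pm x_1\pm\dots\pm x_n$, and in the second each $\ell$ is a coordinate $x_i$.

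We claim that $S$ is rational, with poles only on the hyperplanes $\ell=0$. Let $\mathfrak p_\ell$ be the ideal of the line $\mathbb C\ell$. Choose $N$ with $\prod_\ell\mathfrak p_\ell^N\subset I$, and put $J_\ell=\prod_{\ell'\ne\ell}\mathfrak p_{\ell'}^N$. If $P\in J_\ell$ is homogeneous, then $PS$ is polynomial along $\ker\ell$ and homogeneous of integer degree. Hence $PS\in\mathbb C[x][\ell^{-1}]$. The ideal $\sum_\ell J_\ell$ vanishes only at the origin, so all derivatives of $S$ of high order are rational with the stated poles. An algebraic function with rational first derivatives differs from its normalised trace by a constant. It is therefore rational, and it is regular wherever its derivatives are. The claim follows by descending induction on the order.

Now take $u=\epsilon_1$, write $x'=(x_2,\dots,x_n)$, and expand
$$
\partial_u^rS=\sum_k x_1^{1-k}\sigma_k(x'),
$$
where $\sigma_k$ is homogeneous of degree $k$ and invariant under $W(D_{n-1})$.

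In the first case this is the Taylor expansion at $u$. The function depends on $x'$, because $u^{r+2}\notin I$, and $\sigma_1=0$ by invariance. Choose the least $k\ge2$ with $\sigma_k\neq0$. In the second case $S$ is a Laurent polynomial with a pole along $x_1=0$. Choose the greatest $k$ with $\sigma_k\ne0$, which satisfies $k\ge r+2$.

In both cases $\nabla\sigma_k$ is dominant, by Proposition 3.2 for $D_{n-1}$. So $\det\operatorname{Hess}\sigma_k\ne0$. This determinant is an extreme coefficient of $\det\operatorname{Hess}_{x'}(\partial_u^rS)$, which is therefore non-zero. ∎

## 4. Multiplicities along Lagrangian cones

No group is involved in this section. Let $Y\subset X$ be an irreducible $n$-dimensional subvariety that dominates $V$. For non-zero $G\in R$ define
$$
\operatorname{ord}_YG=\min\{|\lambda| : \partial_y^\lambda G|_Y\neq0\}.
$$
This is the multiplicity of the polynomial $G(x,\cdot)$ at $y$ for a generic point $(x,y)\in Y$. In particular it is additive on products.

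Assume that $Y$ is Lagrangian and stable under $(x,y)\mapsto(sx,s^ry)$, where $r\ge1$ is an integer. Near a generic point, $Y$ is the graph of a map $K=\nabla S$. Here $S=(x\cdot y)/(r+1)$ is homogeneous of degree $r+1$.

**Theorem 4.1.** *Suppose that $n\ge2$ and that the Hessian of $\partial_u^rS$ has rank $n-1$ for some $u$. Then every non-zero $G\in R$ which is homogeneous of weight $d$ with respect to $(1,r)$ satisfies*
$$
d\ge(r+1)\operatorname{ord}_YG .
$$

*Proof.* Suppose not, and put $\mu=\operatorname{ord}_YG$. Both sides are additive, so we may assume that $G$ is irreducible and that $d\le(r+1)\mu-1$. In particular $\mu\ge1$, so $G\notin\mathbb C[x]$.

Put $K_j(x,u)=\partial_u^jK(x)/j!$ and consider the osculating curves
$$
\gamma(s)=\Big(x+su,\ \sum_{j=0}^r s^jK_j(x,u)\Big).
$$
Along such a curve, the transversal coordinate $\eta=y-K(x)$ equals
$$
\eta(s)=-s^{r+1}\big(K_{r+1}+sK_{r+2}+\cdots\big).
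$$
So $G\circ\gamma$ is a polynomial of degree at most $d$ which vanishes to order at least $(r+1)\mu$. It is therefore zero, and its coefficient of $s^d$ gives
$$
G\big(u,K_r(x,u)\big)=0. \tag{4}
$$
By assumption, the map $(x,u)\mapsto(u,K_r(x,u))$ has generic rank $2n-1$. Its image is thus Zariski dense in the hypersurface $G=0$. Since $G$ is irreducible and depends on $y$, the vector
$$
\lambda(x,u)=\nabla_yG\big(u,K_r(x,u)\big)
$$
is not identically zero. Differentiating (4) in $x$ shows that $\lambda$ lies in the kernel of the Hessian of $\partial_u^rS$. Hence $\lambda$ is a non-zero multiple of $x$ for generic $(x,u)$.

We now compute $\lambda$ in a second way. Expand
$$
G(x,K(x)+\eta)=\sum_{j\ge\mu}G_j(x;\eta),
$$
with $G_j$ homogeneous of degree $j$ in $\eta$. The vector polynomial $(\nabla_yG)\circ\gamma$ has degree at most $d-r$, with coefficient $\lambda$ at $s^{d-r}$. It vanishes to order at least $(r+1)(\mu-1)$, and this number is at least $d-r$. So the two numbers are equal, and comparing lowest terms gives
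$$
\lambda=\pm\nabla_\eta G_\mu(x;K_{r+1}).
$$

The terms with $j>\mu$ contribute to $G\circ\gamma$ only from order $(r+1)(\mu+1)\ge(r+1)\mu+2$. Since $G\circ\gamma=0$, we get
$$
G_\mu\big(x+su;\;K_{r+1}+sK_{r+2}\big)=O(s^2).
$$
In particular $G_\mu(x;K_{r+1}(x,u))=0$ identically. Replace $x$ by $x+su$ in this identity and use $\partial_uK_{r+1}=(r+2)K_{r+2}$. This gives
$$
G_\mu\big(x+su;\;K_{r+1}+(r+2)sK_{r+2}\big)=O(s^2).
$$
Subtracting the two relations yields $\lambda\cdot K_{r+2}=0$, and hence $x\cdot K_{r+2}=0$. By Euler's identity,
$$
x\cdot K_{r+2}=-\frac{\partial_u^{r+2}S}{(r+2)!}.
$$
So $\partial_u^{r+2}S=0$ for all $u$, and $S$ is a polynomial of degree $r+1$. Then the Hessian of $\partial_u^rS$ is zero, contrary to the assumption. ∎

## 5. Nilpotent Hamiltonians and their asymptotic cones

Let $F\in R^W$ be a nilpotent Hamiltonian which lies in neither $\mathcal X$ nor $\mathcal Y$, and put $D=\{F,\cdot\}$. For non-zero $G\in R$, let $\deg_DG$ be the degree in $\tau$ of $G(\tau)=e^{\tau D}G$.

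The derivation $D$ commutes with $W$, and $V$ is irreducible. Therefore all non-zero linear forms in $x$ have the same degree $\alpha$, and all non-zero linear forms in $y$ have the same degree $\beta$. Since $Dx_i=\partial F/\partial y_i$ and $Dy_i=-\partial F/\partial x_i$, we have $\alpha,\beta\ge1$. Write
$$
x(\tau)=\bar x\,\tau^\alpha+\cdots,\qquad y(\tau)=\bar y\,\tau^\beta+\cdots .
$$
The *asymptotic cone* $Y$ of $F$ is the closure of the image of
$$
\pi:X\times\mathbb C\to X,\qquad \pi(z,\tau)=\big(\bar x(z)\tau^\alpha,\ \bar y(z)\tau^\beta\big).
$$
It is irreducible and $W$-stable, and it is stable under $(x,y)\mapsto(s^\alpha x,s^\beta y)$.

**Proposition 5.1.** *The cone $Y$ is Lagrangian and dominates both $V$ and $V^*$. If $F$ is homogeneous for a weight $(a,b)$ with positive integer entries, then $a:b=\alpha:\beta$.*

*Proof.* Both components of $\pi$ are non-zero, equivariant, and of non-zero weight under the scaling of $\tau$. They are dominant by Proposition 3.2.

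Let $\omega$ be the symplectic form. Its pull-back under the flow $X\times\mathbb C\to X$ is $\omega\pm d\tau\wedge dF$, which has weights $0$ and $1$ under the scaling of $\tau$. The component of weight $\alpha+\beta\ge2$ of this pull-back is $\pi^*\omega$, which therefore vanishes. So $Y$ is isotropic. Since it dominates $V$, it is Lagrangian.

Now let $F$ have $(a,b)$-weight $d$, and write $s\cdot(x,y)=(s^ax,s^by)$. The derivation $D$ has weight $d-a-b$, so
$$
\pi(s\cdot z,\;s^{a+b-d}\tau)=s\cdot\pi(z,\tau).
$$
If $a:b\ne\alpha:\beta$, then $Y$ is stable under the whole two-dimensional torus, and in particular under the scaling of $y$ alone. The generic fibre of $Y\to V$ is finite, so $y=0$ on $Y$. This is impossible, because $Y$ dominates $V^*$. ∎

**Corollary 5.2.** *A bihomogeneous nilpotent Hamiltonian lies in $\mathcal X$ or in $\mathcal Y$. Any other nilpotent Hamiltonian that is homogeneous for a positive integer weight, and lies in neither algebra, has the form*
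$$
F=f(x)+(\text{mixed terms})+g(y),\qquad f\neq0,\quad g\ne0 .
$$

*Proof.* A bihomogeneous polynomial is homogeneous for non-proportional weights, so the first claim follows from Proposition 5.1. For the second, the leading forms of $F$ for the weights $(1,0)$ and $(0,1)$ are bihomogeneous. They are nilpotent Hamiltonians by Lemma 2.1 with $t=c=0$, and the first claim applies to them. ∎

The next estimate is a Poisson analogue of the degree inequalities of Shestakov and Umirbaev [SU04], in the form given by Vénéreau [Ven11].

**Proposition 5.3.** *If $F$ is homogeneous of weight $d$ with respect to $(\alpha,\beta)$, then*
$$
d<(\alpha+\beta)\operatorname{ord}_YF .
$$

*Proof.* Let $G$ be homogeneous of $(\alpha,\beta)$-weight $m$. Then $G(\tau)=G(\bar x,\bar y)\tau^m+\cdots$, so $\deg_DG=m$ whenever $G|_Y\ne0$. Since $\deg_DF=0<d$, we have $\mu=\operatorname{ord}_YF\ge1$.

As $D$ is a derivation of the Poisson bracket, $\deg_D\{G,G'\}\le\deg_DG+\deg_DG'$. Hence the operator $\partial/\partial y_i=\{\cdot,x_i\}$ raises $\deg_D$ by at most $\alpha$. Moreover $\partial F/\partial y_i=Dx_i$ has degree $\alpha-1$. Choose $\lambda$ with $|\lambda|=\mu$ and $\partial_y^\lambda F|_Y\ne0$. Then
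$$
d-\mu\beta=\deg_D\partial_y^\lambda F\le\mu\alpha-1. \qquad\qquad ∎
$$

Comparing this estimate with Theorem 4.1 gives the classification on which the rest of the paper is based.

**Theorem 5.4.** *Let $F\in R^W$ be a nilpotent Hamiltonian, homogeneous for an integer weight $(a,b)$ with $0<a\le b$. Suppose that $F$ lies in neither $\mathcal X$ nor $\mathcal Y$. Then $r=b/a$ is an integer, and*
$$
F=g\big(y-\nabla k(x)\big)
$$
*for some homogeneous $g\in\mathcal Y$ and some homogeneous $k\in\mathcal X$ of degree $r+1$.*

*Proof.* By Proposition 5.1 we may take $(a,b)=(\alpha,\beta)$. Let $d$ be the weight of $F$, and put $\mu=\operatorname{ord}_YF$. By Corollary 5.2, the part of $F$ of highest degree in $y$ is a non-zero $g\in\mathcal Y$ of degree $d/\beta$. By Proposition 5.3,
$$
d/\beta\le 2d/(\alpha+\beta)<2\mu .
$$

Suppose that $\alpha$ does not divide $\beta$. Choose $\zeta$ with $\zeta^\alpha=1$ and $\zeta^\beta\ne1$. If $(x,y)\in Y$, then also $(x,\zeta^\beta y)\in Y$. So the polynomial $s\mapsto F(x,sy)$ has zeros of order at least $\mu$ at $s=1$ and at $s=\zeta^\beta$. Its degree is less than $2\mu$, so it vanishes, and its top coefficient gives $g(y)=0$. This contradicts the fact that $Y$ dominates $V^*$. Hence $r$ is an integer.

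The field $L=\mathbb C(Y)$ is finite over $\mathbb C(x)$, and $\pi$ embeds it equivariantly in $\mathbb C(X\oplus\mathbb C)$. The function $S=(x\cdot y)/(r+1)$ on $Y$ is $W$-invariant. If it were not a polynomial in $x$, then Proposition 3.3 and Theorem 4.1 would give $d\ge(\alpha+\beta)\mu$, contrary to Proposition 5.3. So $S=k\in\mathcal X$, and $Y$ is the graph of $\nabla k$.

The polynomial $\tilde F=F(x,y+\nabla k(x))$ is again a weighted homogeneous nilpotent Hamiltonian. It vanishes at $y=0$, because $F$ vanishes on $Y$. By Corollary 5.2 it lies in $\mathcal Y$. ∎

## 6. Nilpotent elements and automorphisms of Cherednik algebras

We return to the algebra $U$, with arbitrary parameters $t$ and $c$. The *type* of a non-scalar nilpotent element $F$ is the pair $(p,q)=(\deg_xF,\deg_yF)$.

**Lemma 6.1.** *Let $F\in U$ be a nilpotent element of type $(p,q)$.*

1. *For every weight $\mathsf w=(a,b)$ we have $\mathsf w(F)=\max(ap,bq)$. If $p>0$, then $F_{(1,0)}\in\mathcal X$, and if $q>0$, then $F_{(0,1)}\in\mathcal Y$. In particular, each of $p,q$ is zero or at least $d_1$.*
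2. *If $0<q\le p$, then $T_kF$ has type $(p',q)$ with $p'<p$ for some $k\in\mathcal X$.*

*Proof.* For all but finitely many positive slopes, $F_{\mathsf w}$ is bihomogeneous. By Lemma 2.1 and Corollary 5.2, it then lies in $\mathcal X$ or $\mathcal Y$. Let $p_0$ and $q_0$ be the degrees of the pure $x$-part and the pure $y$-part of $F$, taken to be zero if that part is absent. Then $\mathsf w(F)=\max(ap_0,bq_0)$ for these slopes, and by continuity for all weights. So the support of $F$ lies in the triangle with vertices $(0,0)$, $(p_0,0)$, $(0,q_0)$. This proves (1).

For (2), take $\mathsf w=(q,p)$. The form $F_{\mathsf w}$ contains pure terms in both $x$ and $y$. By Theorem 5.4 it equals $g(y-\nabla k(x))$, and then $(T_kF)_{\mathsf w}=g(y)$ by (3). Now apply (1) to $T_kF$. ∎

Part (2) and its mirror version lower $p+q$ until $p$ or $q$ vanishes. We have proved the following theorem.

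**Theorem 6.2.** *Let $W$ be admissible. An element of $U$ is nilpotent if and only if it is $\mathbf G$-conjugate to an element of $\mathcal X$ or $\mathcal Y$.*

To pass to automorphisms, we describe $\mathcal X$ and $\deg_y$ in terms of the bracket.

**Lemma 6.3.**

1. *If $f\in\mathcal X$ is non-constant, then $\mathcal X$ is the set of nilpotent elements killed by $\operatorname{ad}_f$.*
2. *An element $F\in U$ has $\deg_yF\le j$ if and only if $\operatorname{ad}_{f_0}\cdots\operatorname{ad}_{f_j}F=0$ for all $f_0,\dots,f_j\in\mathcal X$.*

*Proof.* Let $F$ be nilpotent with $q=\deg_yF>0$, so that $F_{(0,1)}=g\in\mathcal Y$. By (2), $\operatorname{ad}_f^qF=(-1)^qq!\,g(\nabla f)$. The gradient of the top homogeneous part of $f$ is dominant by Proposition 3.2, so $g(\nabla f)\neq0$. This proves (1).

For (2), each $\operatorname{ad}_{f_i}$ lowers $\deg_y$. On leading forms for the weight $(0,1)$, it acts as minus the $y$-derivative in the direction $\nabla f_i(x)$. These directions span $V^*$ at every point $x$ off the mirrors. So a product of $\deg_yF$ suitably chosen such operators does not kill $F$. ∎

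**Theorem 6.4.** *Let $W$ be admissible and let $t,c$ be arbitrary. Then*
$$
\operatorname{Aut}U=\mathbf G\,\mathbf F .
$$
*If $\phi\in\operatorname{Aut}U$ preserves $\mathcal X$, then $\phi=T_k\psi$ for some $k\in\mathcal X$ and $\psi\in\mathbf F$.*

*Proof.* Let $\phi\in\operatorname{Aut}U$, and let $f\in\mathcal X$ be non-constant. By Theorem 6.2, after composing $\phi$ with an element of $\mathbf G$ we may assume that $\phi(f)$ lies in $\mathcal X$ or $\mathcal Y$.

Suppose first that $\phi(f)\in\mathcal X$. By Lemma 6.3, $\phi(\mathcal X)=\mathcal X$ and $\phi$ preserves $\deg_y$. Take $g\in\mathcal Y$ of degree $d_1$. Then $\phi(g)$ has type $(p,d_1)$, where $p=0$ or $p\ge d_1$. So Lemma 6.1(2) applies as long as $p\neq0$. After composing $\phi$ with automorphisms $T_k$, which fix $\mathcal X$ pointwise, we may assume that $\phi(g)\in\mathcal Y$. By the mirror version of Lemma 6.3, $\phi$ now also preserves $\mathcal Y$ and $\deg_x$.

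By Schur's lemma, the elements with $\deg_x\le1$ and $\deg_y\le1$ are spanned by $1$ and $h$. Hence $\phi(h)=\kappa h+\text{const}$ with $\kappa\ne0$. If $f'\in\mathcal X$ is homogeneous of degree $m>0$, then $\phi(f')\in\mathcal X$ is homogeneous of degree $m/\kappa$. Since $\deg_x$ is preserved, $\kappa=1$. Thus $\phi$ preserves the eigenspaces of $\operatorname{ad}_h$. On the eigenspace with eigenvalue $m$ the total degree equals $2\deg_y+m$, so $\phi\in\mathbf F$. This also proves the last statement of the theorem.

If $\phi(f)\in\mathcal Y$, we argue in the same way with $x$ and $y$ interchanged in the target, using the automorphisms $T'_k$. We arrive at an automorphism that exchanges $\deg_x$ and $\deg_y$ and sends $h$ to $-h+\text{const}$. It again lies in $\mathbf F$. ∎

## 7. The automorphism group as an amalgamated product

We first recall why $\mathbf F$ is small (cf. [Los22]). Let $N$ be the normaliser of $W$ in $Sp(X)$.

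**Lemma 7.1.** *Passing to leading terms embeds $\mathbf F$ in $N/W$. An element $\psi\in\mathbf F$ maps $\mathcal X$ onto $\mathcal X$, respectively $\mathcal Y$, if and only if its image in $N/W$ maps the span of the $x_i$ onto the span of the $x_i$, respectively the $y_i$.*

*Proof.* The group $W$ acts freely on $X$ outside a set of codimension two. Its complement is simply connected and covers the smooth locus of $X/W$. So a graded Poisson automorphism of $R^W$ lifts to an automorphism of $X$ commuting with dilations, that is, to an element of $N$.

If $\psi\ne1$ acts trivially on leading terms, then $\log\psi$ is a non-zero derivation of $U$ which lowers the degree. Its leading term lifts to a non-zero invariant vector field on $X$ of negative degree. Such a field is constant, and there are no non-zero invariant constant fields. This proves injectivity.

Suppose that the image of $\psi$ preserves the span of the $x_i$, and let $f\in\mathcal X$ have degree $d_1$. Then $\psi(f)$ has type $(d_1,q)$ with $q<d_1$, so $q=0$. By Lemma 6.3, $\psi(\mathcal X)=\mathcal X$. The other case is the same, and the converse is clear. ∎

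If $W$ is a Coxeter group, then $X=V\otimes\mathbb C^2$, and $N$ is generated by $SL_2(\mathbb C)$ and the normaliser of $W$ in $O(V)$. This normaliser permutes the chambers, so it equals $W\rtimes\Gamma$, where $\Gamma$ is the automorphism group of the Coxeter diagram. The group $SL_2(\mathbb C)$ acts on $U$ by filtered automorphisms [EG02, Corollary 5.3]. Its image $\Sigma$ is $PSL_2(\mathbb C)$ if $-1\in W$, and $SL_2(\mathbb C)$ otherwise. Thus $\mathbf F/\Sigma$ embeds in $\Gamma/\langle-w_0\rangle$, where $w_0$ is the longest element.

If $W$ is not a Coxeter group, then $V\not\cong V^*$. In this case $N$ preserves the pair $\{V,V^*\}$, and $\mathbf F$ contains the grading torus as a subgroup of finite index.

Let $\mathbf J$ be the stabiliser of $\mathcal X$ in $\operatorname{Aut}U$. Let $\mathcal X_+$ and $\mathcal Y_+$ be the additive groups of invariants without constant term, acting by $T_k$ and $T'_k$.

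**Theorem 7.2.** *Let $W$ be admissible. If $W$ is a Coxeter group, then*
$$
\operatorname{Aut}U=\mathbf F*_{\mathbf F\cap\mathbf J}\mathbf J,\qquad \mathbf J=\mathcal X_+\cdot(\mathbf F\cap\mathbf J).
$$
*Otherwise,*
$$
\operatorname{Aut}U=(\mathcal X_+*\mathcal Y_+)\rtimes\mathbf F .
$$

*Proof.* Let $F$ be nilpotent of type $(p,q)$ with $q\ge p$, and let $k\in\mathcal X$ have degree $r+1\ge3$. By Lemma 6.1, $F_{(1,r)}=g(y)$. By (3), $(T_kF)_{(1,r)}=g(y+\nabla\bar k)$. This form contains the term $g(\nabla\bar k)$, which is non-zero by Proposition 3.2. Therefore
$$
T_kF\ \text{has type}\ (rq,\,q). \tag{5}
$$

Suppose that $W$ is not a Coxeter group. Then (5) and its mirror version apply to every non-zero $k$ in $\mathcal X_+$ or $\mathcal Y_+$. Apply a non-empty reduced word to a non-constant element of $\mathcal Y$ if the letter acting first is some $T_k$, and of $\mathcal X$ otherwise. Every letter strictly increases the total degree $\max(p,q)$, so the word does not lie in $\mathbf F$. Hence $\mathbf G=\mathcal X_+*\mathcal Y_+$ and $\mathbf G\cap\mathbf F=1$. By Lemma 7.1, $\mathbf F$ preserves the pair $\{\mathcal X,\mathcal Y\}$, so it normalises $\mathbf G$. Theorem 6.4 completes this case.

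Suppose that $W$ is a Coxeter group. Each $T_k'$ is conjugate under $\Sigma$ to an automorphism $T_{\tilde k}$. So by Theorem 6.4, the groups $\mathbf F$ and $\mathbf J$ generate $\operatorname{Aut}U$, and $\mathbf J$ is as stated.

Let $\mathcal N_1$ and $\mathcal N_2$ be the sets of nilpotent elements with $p>q$ and $p\le q$ respectively. A nilpotent element lies in $\mathcal N_1$ exactly when its leading form for the total degree lies in $\mathcal X$. Hence $\mathbf F\cap\mathbf J$ preserves both sets.

By Lemma 7.1, an element of $\mathbf F\setminus\mathbf J$ takes the span of the $x_i$ to the span of the forms $\kappa x_i+\nu y_i$, with $\nu\ne0$. It therefore maps $\mathcal N_1$ into $\mathcal N_2$. An element of $\mathbf J\setminus\mathbf F$ has the form $T_k\psi$ with $\deg k\ge3$ and $\psi\in\mathbf F\cap\mathbf J$. By (5) it maps $\mathcal N_2$ into $\mathcal N_1$.

The subgroup $\mathbf F\cap\mathbf J$ has infinite index in both groups. The ping-pong lemma for amalgams [LS77, §III.12] now gives the result. ∎

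When the Coxeter diagram has no automorphisms other than $1$ and $-w_0$, we have $\mathbf F=\Sigma$, and the answer becomes explicit.

**Corollary 7.3.** *Let $W$ be of type $B_n$ $(n\ge3)$, $D_n$ ($n$ odd), $I_2(m)$ ($m$ odd), $H_3$, $H_4$, $E_7$ or $E_8$. Then for all $t$ and $c$,*
$$
\operatorname{Aut}U=\mathbf G\cong\Sigma*_B\big(\mathbb C[V]^W_{\ge3}\rtimes B\big).
$$
*Here $B$ is a Borel subgroup of $\Sigma$, acting through its torus by the grading. In particular, the quantum algebras and the Calogero–Moser spaces of $W$ all have the same automorphism group.*

The case $t=c=0$ gives an equivariant version of Jung's theorem in higher dimensions.

**Corollary 7.4.** *Let $W$ be admissible. Every $W$-equivariant polynomial symplectomorphism of $V\oplus V^*$ is a product of maps (1) and a linear map.*

*Proof.* By Theorem 6.4 and Lemma 7.1, it agrees with such a product on $R^W$. The two maps then differ by an element of $W$, which is linear. ∎

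## 8. Concluding remarks

We have described the nilpotent elements and the automorphism groups of spherical Cherednik algebras for all admissible groups. Among the irreducible Coxeter groups, the types $A_n$ $(n\ge4)$ and $E_6$ remain open.

Admissibility enters only through Propositions 3.2 and 3.3. For the symmetric group $S_m$ with $m\ge5$, Proposition 3.2 is false, because the essential dimension of $S_m$ is at most $m-3$ [BR97]. To treat these groups one would have to use nilpotency to prove that the asymptotic cone dominates $V$, and to replace Proposition 3.3. Some use of the group is unavoidable: without it, $x_1^py_2^q$ is already a counterexample to Corollary 5.2.

It would also be interesting to describe the automorphisms of the full algebra $H_{t,c}$, which has many inner automorphisms. Another question is whether a Calogero–Moser space of higher rank has further automorphisms that do not preserve the Poisson bracket up to a scalar.
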